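# Zero can lie in the global attractor of the two-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Constantin asked for a proof that zero belongs to the global attractor of the periodic 2D Navier–Stokes equations only when the force vanishes. We show that this statement is false. For every viscosity and every rectangular torus, there is a smooth, nonzero, time-independent force for which a solution bounded on the whole time axis is exactly at rest at one instant.

## 1. Introduction

On $\mathbb R^2/(L_1\mathbb Z\times L_2\mathbb Z)$ consider
$$\partial_tu+u\cdot\nabla u+\nabla \mathrm p=\nu\Delta u+g,\qquad \operatorname{div}u=0,\qquad \int u=0,$$
where $g$ is time-independent, divergence-free and of mean zero. The global attractor $\mathcal A_g$ consists of the values of solutions that are defined and bounded in $L^2$ for all $t\in\mathbb R$.

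Constantin's problem, recorded in [FJYZ], is to prove that $0\in\mathcal A_g$ only if $g=0$. It is tied to lower bounds for the energy on the attractor. To my knowledge, the best previous results are the following.

* Dascaliuc, Foias and Jolly [DFJ] observed that $0\in\mathcal A_g$ forces $g$ to be smooth. They also bounded the energy from below for certain forces concentrated in high modes.
* Foias, Jolly, Lan, Rupam, Yang and Zhang [FJL] made the smoothness quantitative.
* Foias, Jolly, Yang and Zhang [FJYZ] proved that the exceptional forces form a meagre subset of $C^\infty$. They characterized these forces by a Taylor series criterion and showed that no Stokes eigenfunction is exceptional.

We settle the problem in the negative.

**Theorem.** *For all $\nu,L_1,L_2>0$ there is a smooth force $g\neq0$ with $0\in\mathcal A_g$. Moreover, there are such forces $g_n$, and Stokes eigenfunctions $g_n^0$, with $\|g_n-g_n^0\|_{L^2}/\|g_n^0\|_{L^2}\to0$.*

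In particular, no positive lower bound for the energy on $\mathcal A_g$ holds for all nonzero forces.

**Outline.** The solution is a strong cellular flow that drifts along its separatrices. The drift speed is set by a shear mode whose Stokes eigenvalue lies just below that of the cells. Boundary layers at the separatrices couple the two modes. In backward time, the complex amplitude $z$ of the cells and the speed $c$ approximately satisfy
$$z'=z+icz+1,\qquad c'=c-d_*\sqrt{|z|}\,c+\text{const}.$$
For suitable constants, the solution starting at the origin is bounded (§3).

All the other modes must vanish at the same instant, and we arrange this by correcting the force. This is an inverse source problem with final data, in the sense of [I]. We solve it uniformly in the Reynolds number (§§4–5), mainly by means of the multiplier in Lemma 4. A fixed point argument finishes the proof (§6).

The only nonstandard result we quote is Koralov's theorem on effective diffusivity [K]. The use of enstrophy minus energy goes back to Arnold and to Marchioro [M]. Averaging along streamlines is in the spirit of Freidlin and Wentzell.

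## 2. Setting

### 2.1 Rescaling and symmetry

Take $k_i\in(2\pi/L_i)\mathbb N$ and put $x=k_1x_1$, $y=k_2x_2$, $s=-\nu|k|^2t$. We consider flows that are $2\pi$-periodic in $x$ and $y$. Set
$$a=\frac{k_2^2}{|k|^2},\quad \Lambda=-(1-a)\partial_x^2-a\partial_y^2,\quad K=1-\Lambda^{-1},\quad \{F,G\}=F_xG_y-F_yG_x .$$
Suitable constant multiples $\omega,f$ of $\operatorname{curl}u,\operatorname{curl}g$ satisfy
$$\omega'=\omega+\Lambda K\omega+\{\Lambda^{-1}\omega,K\omega\}+f,\tag{1}$$
where $'=d/ds$. We seek a solution that is bounded on $s\ge0$ and has $\omega(0)=0$.

The available values of $a$ are dense in $(0,1)$. So for any integer $N\ge2$ we can take
$$4N^2a=(1+\epsilon)^{-1}$$
with $\epsilon>0$ arbitrarily small. We write $\Lambda^0,K^0$ for the operators at $\epsilon=0$. We first fix the constants of §3, then fix $N$ in §4, and finally let $\epsilon\to0$. Constants may depend on parameters already fixed.

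We work in the closed span of the real and imaginary parts of $e^{imx}\sin ny$ with $m+n$ even. This class is preserved by the bracket. Sobolev norms are written $\|\cdot\|_\alpha$, and $\|\cdot\|=\|\cdot\|_0$. *Even* and *odd* refer to $x\mapsto-x$, and $F=F_{\rm ev}+F_{\rm od}$. Sobolev embedding gives
$$\|\{v,p\}\|_{-1}\le C\min\big(\|v\|_{17/8}\|p\|,\ \|v\|_2\|p\|_{1/8}\big).\tag{2}$$

Put
$$\Phi=\cos x\sin y,\quad X=\{\Phi,\cdot\},\quad e_j=\sin2jy,\quad V=\operatorname{span}(\Phi,\Phi_x,e_N).$$
Let $Q$ be the orthogonal projection onto $V^\perp$, and $\Pi_{\rm lo}$ the one onto $\operatorname{span}(e_1,\dots,e_{N-1})$. We have $K\Phi=K\Phi_x=0$ and $Ke_N=-\epsilon e_N$. Uniformly for small $\epsilon$, $K$ is negative definite on the range of $\Pi_{\rm lo}$ and positive definite on the range of $Q-\Pi_{\rm lo}$.

The operator $X$ is skew and exchanges parities. The symmetries of our class permute the four cells of $\Phi$ transitively. Hence $\ker X\subset L^2$ consists of the functions $\Upsilon(\Phi)$ with $\Upsilon(-t)=-\Upsilon(t)$. They are even and contain only harmonics with odd $m$. Let
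$$\mathcal K=\{p\in H^1:\ Xp=0,\ p\perp\Phi\}\subset V^\perp,$$
and let $\overline{\mathcal K}$ be its closure in $L^2$.

Let $\chi_\infty=-\sum_{j\ge1}e_j/j$, which equals $y-\pi/2$ for $0<y<\pi$. Then $X\chi_\infty=\Phi_x$.

There are odd trigonometric polynomials $\xi_j$ in our class with $X\xi_j=e_j$. Indeed, on polynomials in $A=\sin x\sin y$ and $B=\cos y$ we have $X=\sin y\,(A\partial_B-B\partial_A)$. The rotation generator is invertible on homogeneous polynomials of odd degree, and $e_j/\sin y$ contains only odd powers of $B$.

Put $\xi=\xi_N$. The pairing of $(\Phi,\Phi_x,e_N)$ with $(\Phi,\xi,\chi_\infty)$ is diagonal and invertible, with
$$\langle\Phi_x,\xi\rangle=-\langle e_N,\chi_\infty\rangle=\|e_N\|^2/N.\tag{3}$$

### 2.2 Absorbing the shear mode

Let $\Xi=\{\cdot,\xi\}$. The operator $e^{\delta\Xi}$ is composition with an area-preserving flow. It preserves our class, parity and the bracket. For functions $F$ and operators $L$ write
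$$F_\delta=e^{-\delta\Xi}F,\qquad L_\delta=e^{-\delta\Xi}Le^{\delta\Xi}.$$
The coefficients of the elliptic operator $\Lambda_\delta$ are smooth in $\delta$. So $\Lambda_\delta^{-1}$, $K_\delta$ and $(K^{-1}Q)_\delta$ are smooth in $\delta$ in their natural operator norms, uniformly in small $\epsilon$.

The function $y_\delta-y$ is smooth, periodic, even and $O(\delta)$, and it lies in our class. Since $\Xi\Phi=e_N$, in every $C^k$ we have
$$(\Phi+\delta e_N)_\delta=\Phi+O(\delta^2),\qquad Xy_\delta=(\Phi_x)_\delta+O(\delta^2).\tag{4}$$

### 2.3 The boundary layer

For $\rho\ge1$ define $\chi_\rho$ and $D(\rho)$ by
$$(\Lambda^0+\rho X)\chi_\rho=\rho\Phi_x,\qquad D(\rho)=\langle\Lambda^0\chi_\rho,\chi_\rho\rangle=\rho\langle\Phi_x,\chi_\rho\rangle .$$

Koralov [K, Theorem 1.1] proved the following; see also [FP]. If a smooth periodic stream function has nondegenerate critical points and defines a cellular flow, then its effective diffusivity at molecular diffusivity $\varepsilon$ is $\sqrt\varepsilon\,(D_0+o(1))$, with $D_0$ a nondegenerate matrix.

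In our setting, the effective diffusivity in the $y$ direction is $\rho^{-1}(D(\rho)/4\pi^2+\text{const})$. Therefore
$$D(\rho)/\sqrt\rho\to D_*\in(0,\infty).\tag{5}$$
The case of square periods suffices for this. It covers, by rescaling, all $a$ with $\sqrt{a/(1-a)}$ rational. The remaining $a$ follow by comparison of quadratic forms in the formula $D=\rho^2\langle\Phi_x,(\Lambda+\rho^2X^*\Lambda^{-1}X)^{-1}\Phi_x\rangle$.

**Lemma 1.** *The functions $\chi_\rho-\chi_\infty$ and $u_j=(\rho\partial_\rho)^j\chi_\rho$, $j=1,2$, are $O(\rho^{-1/4})$ in $H^{-1}$ and $O(\rho^{-1/24})$ in $H^{1/8}$. Also, $\chi_\rho,u_1,u_2$ are $O(\rho^{1/4})$ in $H^1$.*

*Proof.* We have $(\Lambda^0+\rho X)u_1=\Lambda^0\chi_\rho$ and $(\Lambda^0+\rho X)u_2=\Lambda^0(2u_1-\chi_\rho)$. By (5),
$$\|u_j\|_1+\rho\|Xu_j\|_{-1}\le C\rho^{1/4}.$$
The same bound holds for the even and odd parts.

The function $\chi_\rho$ changes sign under $(x,y)\mapsto(-x,\pi-y)$. Hence $u=(u_j)_{\rm ev}$ vanishes where $\cos y=0$. On $|y|<\pi/2$ put $b=(1+|y|)\arcsin(\sin x)$. Then
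$$-Xb\ge\Omega:=\sin^2x\,|\sin y|+|\cos x\cos y|.$$
Integrating by parts on this strip and on its translate gives
$$\int\Omega u^2\le C\|u\|_1\|Xu\|_{-1}\le C\rho^{-1/2}.$$
Since $\Omega^{-1}\in L^{5/4}$, we get $\|u\|_{-1}\le C\|u\|_{L^{10/9}}\le C\rho^{-1/4}$.

Since $\Omega\ge\min(|\sin y|,|\cos y|)$, Poincaré's inequality on strips of width $l=\rho^{-1/3}$ gives
$$\|u\|^2\le Cl^{-1}\rho^{-1/2}+Cl^2\rho^{1/2}\le C\rho^{-1/6}.$$
Interpolation gives the $H^{1/8}$ bound. The odd part is treated in the same way after the substitution $(x,y)\mapsto(\frac\pi2-y,\frac\pi2-x)$, which preserves $\Phi$.

Integrating $u_1\,d\rho/\rho$ shows that $\chi_\rho$ converges at the stated rates. The limit differs from $\chi_\infty$ by an element of $\ker X$ that changes sign under $(x,y)\mapsto(-x,\pi-y)$. Such an element is zero. ∎

## 3. The reduced system

For small $\eta,\beta>0$ put $\kappa=\beta^3/\pi^2$ and $d_*=\beta\kappa^{-3/2}$. Let $J_0$ be smooth and nondecreasing, zero exactly on $|r-1|\le10\eta$, and equal to $\pm20\eta$ when $\pm(r-1)\ge11\eta$. With $z=re^{i\theta}$ and $z(0)=c(0)=0$, consider
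$$z'=z+icz+1-Je^{i\theta}+\mathcal E_1,\qquad c'=c-d_*\sqrt r\,c+\frac{\pi\gamma}{2\kappa^2}+\mathcal E_2,\tag{6}$$
where $J=\kappa J_0(r/\kappa)\mathbf 1_{s\ge1}$. The term $J$ is an artificial confinement. In §6 we choose $\gamma$ so that it vanishes identically.

**Lemma 2.** *One can fix $\eta,\beta$ so that the following holds for $|\gamma-1|\le\eta$. Suppose that $|\mathcal E_i|\le\beta^5$ as long as $r\le10\kappa$ and $|c|\le10/(\beta\kappa)$. Then the solution never leaves this region, and:*

1. *$r\asymp\min(s,1)$, $|c|\le Cr$, and $J=0$ on $[0,2]$.*
2. *$J$ does not take both signs. If $\gamma=1\pm\eta$, then $\pm J>0$ somewhere.*
3. *If $\mathcal E_1=\mathcal E_2=0$ and $m\ge3$ is odd, then*
$$\int_0^\infty e^{-s}(\cos m\theta-\cos\theta)\,ds\ge-\tfrac9{10}(m^2-1)\int_0^\infty e^{-s}r\,ds .$$

*Proof.* We take $\eta$ small and then $\beta$ much smaller. Use the time $t=s/\kappa$, and rename $z/\kappa$ and $\kappa c$ as $z$ and $c$. Up to errors $O(\beta^5)$,
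$$\dot z=\kappa z+icz+1-\kappa J_0(r)e^{i\theta},\qquad \dot c=\kappa c-\beta\sqrt r\,c+\pi\gamma/2,$$
with $J_0$ omitted for $t<1/\kappa$.

*Initial stage.* As $\beta\to0$, the solution converges in $C^1$ on bounded intervals to
$$c=\pi\gamma t/2,\qquad z=e^{i\pi\gamma t^2/4}\int_0^te^{-i\pi\gamma\sigma^2/4}d\sigma .$$
This $z$ is nonzero for $t>0$, because the Fresnel sine integral is positive. Its modulus tends to $\gamma^{-1/2}$.

For $t\ge t_0=8/\pi$ write $z=\varrho e^{i\vartheta}+i/c$. As long as $\frac12\le\varrho\le2$, we have $c\asymp\min(t,1/\beta)$, $\dot c=O(1)$, and
$$\dot\varrho=\frac{\dot c}{c^2}\sin\vartheta+\kappa(\varrho-J_0(\varrho))+O(\kappa/c),\qquad \dot\vartheta=c+\frac{\dot c\cos\vartheta}{c^2\varrho}+O(\kappa).\tag{7}$$
Put $t_1=\beta^{-3/2}$. For large $t_*$ we have $\int_{t_*}^{t_1}c^{-2}dt=O(t_*^{-1}+\beta^{1/2})$. Hence $\varrho(t_1)=\gamma^{-1/2}+o(1)$.

*Averaging.* Let $u=\pi\gamma/2-\beta c\sqrt\varrho$. For $t\ge1/\beta$ we have $r=\varrho+c^{-1}\sin\vartheta+O(\beta^2)$, so
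$$\dot c=u-\frac{\beta\sin\vartheta}{2\sqrt\varrho}+O(\beta^2),\qquad \dot u=-\beta\sqrt\varrho\,u+O(\beta^2).$$
Thus for $t\ge t_1$ we have $u=O(\beta)$ and $\dot u=O(\beta^2)$. Consequently
$$\frac{\dot c}{\kappa c^2}=\alpha(t)-2\gamma^{-2}\sqrt\varrho\,\sin\vartheta+O(\beta),\qquad \alpha=O(1),\quad\dot\alpha=O(\beta).\tag{8}$$
The angle $\vartheta$ turns at a speed of order $1/\beta$, which varies by $O(\beta)$ on a unit interval. Integrating (7) therefore gives
$$\varrho(t+1)-\varrho(t)=\kappa\big[\varrho-\gamma^{-2}\sqrt\varrho-J_0(\varrho)+O(\beta)\big].$$
For $\varrho-1=O(\eta)$, the first two terms in the bracket equal $\frac12(\varrho-1)+2(\gamma-1)+O(\eta^2)$. We draw three conclusions.

* Gronwall's inequality gives $|\varrho-1|\le9\eta$ on $[t_1,2/\kappa]$.
* The increments point inward when $12\eta\le|\varrho-1|\le13\eta$. This closes the bootstrap and proves 1.
* The increments point outward when $8\eta\le|\varrho-1|\le9\eta$, so $J$ cannot take both signs. For $\gamma=1\pm\eta$ they have sign $\pm$ and are bounded away from zero until $J$ becomes nonzero. This proves 2.

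*Proof of 3.* Put $b=1/(c\varrho)$ and
$$\Gamma(\vartheta,b)=\int_0^\vartheta\cos\big(m\arg(e^{i\sigma}+ib)\big)\,d\sigma .$$
For odd $m$ the integrand changes sign under $\sigma\mapsto\pi-\sigma$. Hence $\Gamma$ is periodic in $\vartheta$, and
$$|\Gamma|\le\frac\pi2,\qquad |\Gamma_b|\le\frac{\pi m}{2(1-b)},\qquad \Gamma(\vartheta,0)=\frac{\sin m\vartheta}m .$$
Moreover,
$$\cos m\theta=\frac d{dt}\frac\Gamma c+\Big[\frac{\Gamma\dot c}{c^2}-\frac{\Gamma_b\dot b}c-\frac{\dot\vartheta-c}c\cos m\theta\Big].$$

In the limit $\beta=0$, $\gamma=1$, we have $c(t_0)=4$ and $|\varrho-1|\le1/c$, so $b\le\frac13$. By (7), the bracket is then at most $(\frac\pi2+\frac{\pi m}3+\frac13)\dot c/c^2$ in modulus. For small $\beta$, its integral over $[t_*,t_1]$ is $O(m/t_*+m\beta^{1/2})$. Its integral against $e^{-\kappa t}$ over $[t_1,\infty)$ is $O(m\beta)$ by (8), because $\sin m\vartheta$ is orthogonal to $1$ and to $\sin\vartheta$.

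Adding the interval $[0,t_0]$ and the boundary term, we get for small $\eta,\beta$
$$\Big|\int_0^\infty e^{-\kappa t}\cos m\theta\,dt\Big|\le\frac8\pi+\frac\pi4+\frac1{12}+\frac{\pi m}{12}+m\,o(1)\le4+\frac m3 .$$
The equation for $r$ gives $\int e^{-\kappa t}\cos\theta\,dt=O(\eta)$, and we have $\kappa\int e^{-\kappa t}r\,dt=1+O(\eta)$. Since $4+m/3\le\frac58(m^2-1)$ for $m\ge3$, assertion 3 follows. ∎

## 4. The inverse problem averaged along streamlines

On $\overline{\mathcal K}$, the form $\mathfrak a(p,\varphi)=\langle(K^0)^{-1}p,\varphi\rangle$ is an inner product equivalent to that of $L^2$. On $\mathcal K$ we use the inner product $\langle\Lambda^0p,\varphi\rangle$. By the symmetry of $\Phi$ it equals $\langle p_x,\varphi_x\rangle$, so it does not depend on $N$.

Choose an orthonormal basis $\varphi_j$ of $\mathcal K$ with $\langle\Lambda^0\varphi_j,\cdot\rangle=\mu_j\mathfrak a(\varphi_j,\cdot)$, where $0<\mu_j\to\infty$. For $\lambda\ge0$ and uniformly bounded operators $T(s)$, consider
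$$\mathfrak a(p'-\lambda p,\varphi)=\langle\Lambda^0p+T(s)h,\varphi\rangle\qquad(\varphi\in\mathcal K).\tag{9}$$
If $h=0$, the only solution that is bounded in $\mathcal K$ as $s\to\infty$ is zero. In general, a bounded solution with $p(0)=0$ requires
$$\int_0^\infty e^{-(\lambda+\mu_j)s}\langle T(s)h,\varphi_j\rangle\,ds=0\quad\text{for all }j.\tag{10}$$

Call $(\lambda,T)$ *nondegenerate* if (10) has no nonzero solution $h\in(K^0)^{-1}\overline{\mathcal K}$. For example, integration by parts shows that $T=r'-\lambda r$ is nondegenerate whenever $r(0)=0$ and $r>0$ is bounded. Write $\mathsf t_\theta F=F(\cdot+\theta,\cdot)$.

**Lemma 3.** *One can fix $N$ so that $\big(1,\ r'-r+t(\mathsf t_{-\theta}-\cos\theta)\big)$ is nondegenerate for all $t\in[0,1]$ and all solutions in Lemma 2 with $\mathcal E_i=0$.*

*Proof.* Let $\Pi_m$ be the projection onto the $x$-harmonics $\pm m$, and put
$$b_m(\mu)=t\,\frac{\int_0^\infty e^{-(1+\mu)s}(\cos m\theta-\cos\theta)\,ds}{\int_0^\infty e^{-(1+\mu)s}r\,ds}.$$
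Since $\theta=O(s^2)$, we have $|b_m(\mu)|\le Cm^\alpha(1+\mu)^{1-2\alpha}$ for $0\le\alpha\le1$.

With $k=K^0h=\sum k_j\varphi_j$, condition (10) reads
$$k_j=-\sum_{m\ge3\text{ odd}}b_m(\mu_j)\langle\Pi_mh,\varphi_j\rangle .$$
Bessel's inequality gives
$$\Big(\sum_j\langle\Pi_mh,\varphi_j\rangle^2\Big)^{1/2}\le\frac{\|\Pi_mh\|}m\le\frac{2\|\Pi_mk\|}m.$$
Taking $\alpha=\frac38$ yields $\sum k_j^2\mu_j^{-1/2}<\infty$, so $k\in H^{1/2}$ by interpolation. Taking $\alpha=\frac12$ then yields $k\in\mathcal K$. Define $\mathsf M\varphi_j=\mu_j\varphi_j$. Then
$$\|k_x\|^2=-\sum_{m\ge3\text{ odd}}\langle\Pi_mh,b_m(\mathsf M)k\rangle.\tag{11}$$

We claim that for each $\mu>0$, the spectral projection $\mathbf 1_{[\mu,\infty)}(\mathsf M)$ tends strongly to zero on $\mathcal K$ as $N\to\infty$. Let $p_N$ lie in its range and be bounded in $\mathcal K$. Then $\mathfrak a(p_N,p_N)$ is bounded. On each mode $\cos x\sin ny$ with $n\ge3$, the multiplier $(K^0)^{-1}$ tends to infinity. So any weak limit $p=\Upsilon(\Phi)$ satisfies $\Pi_1p=0$, that is,
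$$\int_0^l\frac{\Upsilon(v)\,v\,dv}{\sqrt{l^2-v^2}}=0\quad\text{for a.e. }l\in(0,1).$$
The Abel transform is injective, so $p=0$. Thus the projections tend to zero weakly, and hence strongly.

Suppose the lemma fails for a sequence $N\to\infty$, and normalize $\|k_x\|=1$. Along a subsequence, $k\to k^*$ weakly in $\mathcal K$ and strongly in $L^2$, and $b_m(0)\to b_m^*$ for every $m$. For each $m$ the functions $b_m$ are uniformly bounded and equicontinuous at $0$. The claim therefore gives $b_m(\mathsf M)k\rightharpoonup b_m^*k^*$.

The terms of (11) are $O(m^{-3/2})$, so we can pass to the limit. By Lemma 2(3),
$$1=-\sum_mb_m^*\frac{m^2}{m^2-1}\|\Pi_mk^*\|^2\le\tfrac9{10}\|k_x^*\|^2\le\tfrac9{10},$$
a contradiction. ∎

## 5. The linear problem at large Reynolds number

### 5.1 Formulation

The subscript ul denotes the supremum of norms over unit intervals in $s\ge0$. Put
$$\mathcal X=\{W\in H^1_{\rm ul}(H^1):W(0)=0\},\qquad\mathcal Y=\{S\in H^1_{\rm ul}(H^{-1}):S(0)=0\}.$$

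We consider sequences with $R=R_n\to\infty$ and suppress the index. A *limit* of a sequence $F$ is a subsequential weak limit of $F$ on $(0,\infty)$, or of translates $F(s_n+\cdot)$ on $\mathbb R$ with $s_n\to\infty$. We call $F$ *tame* if $F(0)=0$, $F$ is bounded in $H^1_{\rm ul}$, and
$$\lim_{\tau\to0}\limsup_n\|F'\|_{L^2(0,\tau)}=0.$$

Given $S\in\mathcal Y$, we seek $W\in\mathcal X$, $h\in L^2$ and $\ell\in H^1_{\rm ul}(V)$ such that
$$\begin{gathered}W'=RrXp+\ell_\delta+G,\qquad G=\lambda W+\Lambda_\delta p+\mathcal BW+Th+S,\qquad p=K_\delta W,\\ W\perp\Phi,\ \xi,\ \zeta,\qquad \Pi_{\rm lo}h=0,\qquad\ell(0)=0.\end{gathered}\tag{12}$$
Here $\zeta=\chi_R+y_\delta-y$, and
$$\mathcal BW=-\delta'\Xi W-\varpi(\partial_x)_\delta W+\{v,K_\delta W\}+\{\Lambda_\delta^{-1}W,q\}.$$
The coefficients $r,\delta,\varpi,v,q,T$ depend on $s$. We call a sequence of coefficients *admissible* if the following hold uniformly.

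* **(A1)** $\lambda\in[0,1]$, $r\asymp\min(s,1)$, and $r'-1$ is tame.
* **(A2)** $\epsilon\ge0$ and $\epsilon+|\delta|+|\delta'|+\|\sqrt r\,\delta''\|_{L^2_{\rm ul}}\le CR^{-1/2}$.
* **(A3)** $|\varpi|\le C\sqrt r+o(1)$, $\|\sqrt r\,\varpi'\|_{L^2_{\rm ul}}\le C$, and $\|\sqrt r\,\varpi'\|_{L^2(0,\tau)}\le C\sqrt\tau+o(1)$.
* **(A4)** $v$ and $q$ vanish at $s=0$ and are bounded in $H^1_{\rm ul}(H^{17/8})$ and $H^1_{\rm ul}(H^{1/8})$, respectively. All limits of $q$ take values in $\mathbb R\chi_\infty+\ker X$.
* **(A5)** $T(s)$ is bounded on $L^2$, and $(T-1)h$ is tame in $H^{-1}$ whenever $h$ is bounded in $L^2$. Every subsequence has a further subsequence along which $\lambda\to\lambda^0$ and $T(s)^*\to T^0(s)^*$ strongly, with $(\lambda^0,T^0)$ nondegenerate.

If $W$ is bounded in $\mathcal X$, then $\|W(s)\|_1\le C\sqrt s$. By (2), $\mathcal BW$ is then tame in $H^{-1}$. Note also that (12) gives $W'(0)=h$.

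With $s_1=R^{-2/5}$, define for $V$-valued functions
$$[\ell]=\|\langle\ell,e_N\rangle\|_{H^1_{\rm ul}}+R^{-1/2}\|\ell\|_{H^1_{\rm ul}}+\|\ell\|_{H^1(0,2s_1)}.$$

Write $\mathfrak b(F,\tilde F)=\langle K_\delta F,\tilde F\rangle$ and $\mathfrak b(F)=\mathfrak b(F,F)$. This form is nonnegative on odd functions. Suppose $F$ is bounded in $L^2$ and asymptotically orthogonal to $\Phi,\xi,\chi_\infty$. Then (3) gives
$$\|F\|^2\le C\big(\mathfrak b(F)+C\|\Pi_{\rm lo}F\|^2\big)+o(1),\qquad \|F\|_1\le C\|K_\delta F\|_1+o(1).\tag{13}$$
We also use (13) integrated in time.

### 5.2 The multiplier

For functions of $\sigma>0$, a dot denotes $d/d\sigma$. Let $\Theta=\sigma\partial_\sigma$ and
$$A_jF=(j+\Theta)^{-1}F=\sigma^{-j}\!\int_0^\sigma t^{j-1}F\,dt,\qquad A_-F=(1-\Theta)^{-1}F=\sigma\!\int_\sigma^\infty t^{-2}F\,dt .$$
By Hardy's inequalities, $A_1,A_3,A_-$ are bounded on $L^2(d\sigma)$ and on $L^2(\sigma^{-2}d\sigma)$. Define
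$$MF=F+\tfrac32A_1F+\tfrac32A_-F_{\rm ev}+\tfrac12A_3F_{\rm od}.$$

**Lemma 4.** *Let $p\in H^1(H^1)$ and $Y\in L^2(H^1)\cap H^1(H^{-1})$ have bounded support in $[0,\infty)$, with $p(0)=0$. Let $\delta$ be constant. Then*
$$\int\langle X(\sigma p)^{\cdot},M\dot p\rangle=0,\qquad\int\langle\Lambda\dot p,M\dot p\rangle\ge\int\langle\Lambda\dot p,\dot p\rangle,$$
$$-\int\mathfrak b(\dot Y,MY)\ge2\mathfrak b(Y_{\rm ev}(0))+\tfrac43\mathfrak b(Y_{\rm od}(0))+\tfrac32\int\mathfrak b(Y_{\rm od}-A_1Y_{\rm od})\frac{d\sigma}\sigma .$$
*The last relation is an equality if $Y$ is even.*

*Proof.* On even and odd functions, respectively,
$$M=\frac{4-\Theta^2}{1-\Theta^2},\qquad M=\frac{(4+\Theta)(2+\Theta)}{(3+\Theta)(1+\Theta)} .$$
Put $Z=(\sigma p)^\cdot$ and $L=1+(2-\Theta)^{-1}$. In $L^2(d\sigma/\sigma)$ we have $L^*=1+(2+\Theta)^{-1}$. From $\Theta\sigma=\sigma(\Theta+1)$ we get
$$\sigma M\dot p=LZ_{\rm ev}+L^*Z_{\rm od}.$$
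The first integral therefore equals $\int(\langle XZ_{\rm od},LZ_{\rm ev}\rangle+\langle XZ_{\rm ev},L^*Z_{\rm od}\rangle)\,d\sigma/\sigma$. This is zero because $X$ is skew.

The second assertion holds because $\Theta+\frac12$ is skew on $L^2(d\sigma)$, so $A_1,A_3,A_-$ are accretive.

For the third we may assume, by density and Fatou's lemma, that $Y$ is smooth. If $F=A_jY$, then $Y=jF+\sigma\dot F$, and integration by parts gives
$$-\int\mathfrak b(\dot Y,F)=\frac1{2j}\mathfrak b(Y(0))+\int\sigma\,\mathfrak b(\dot F).$$
If $F=\frac12(A_1+A_-)Y$, then $Y=F-\Theta^2F$ and $-\int\mathfrak b(\dot Y,F)=\frac12\mathfrak b(Y(0))$. Apply the first formula to $Y_{\rm od}$ and the second to $Y_{\rm ev}$, and add $-\int\mathfrak b(\dot Y,Y)=\frac12\mathfrak b(Y(0))$. ∎

### 5.3 Compactness

**Proposition 5.** *Let the coefficients be admissible, and let (12) hold with $W,h,S$ bounded in $\mathcal X,L^2,\mathcal Y$.*

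* **(a)** *We have $[\ell]\le CR^{1/4}$. All limits satisfy $p^0(s)\in\mathcal K$ and $W^0=(K^0)^{-1}p^0$. In particular, $\sup_s\|W_{\rm od}\|\to0$.*
* **(b)** *Suppose that $S\to0$ in $\mathcal Y$, or that $S$ is tame in $H^{-1}$, bounded in $L^\infty(L^2)$, and has only odd limits. Then $\|h\|+\sup_s\|W\|_1\to0$.*
* **(c)** *If $S\to0$ in $\mathcal Y$, then $W\to0$ in $\mathcal X$.*

*Proof.* Write $Y=W'$ and $P=p'$. Then $P=K_\delta Y+O(R^{-1/2})W$, where the last operator preserves parity. The function $G$ is bounded in $H^1_{\rm ul}(H^{-1})$.

**Step 1: proof of (a).** We test (12) against $\Phi,\xi,\zeta$. We have $\langle Xp,\Phi\rangle=0$ and $\langle Xp,\xi\rangle=-\langle W,K_\delta e_N\rangle$. Since $p\perp(\Phi_x)_\delta$, we also have
$$R\langle Xp,\zeta\rangle=\langle p,\Lambda^0\chi_R\rangle-R\langle p,Xy_\delta-(\Phi_x)_\delta\rangle .$$
Furthermore, $\langle Y,\zeta\rangle=-\langle W,\zeta'\rangle$ and $\langle(\Phi_x)_\delta,\zeta\rangle=O(R^{-1/2})$. By (3), (4) and Lemma 1,
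$$\ell_{\rm od}=\frac{Rr\langle W,K_\delta e_N\rangle-\langle G,\xi\rangle}{\langle(\Phi_x)_\delta,\xi\rangle}\,\Phi_x,\qquad\|\ell_{\rm ev}\|_{H^1_{\rm ul}}\le CR^{1/4}.\tag{14}$$
The function $K_\delta e_N$ and its time derivative are $O(R^{-1/2})$. Hence $[\ell]\le CR^{1/4}$, and $R^{-1/2}\ell$ is tame.

Dividing (12) by $R$ gives $Xp^0=0$. Also $p^0=K^0W^0\perp V$, so $p^0\in\mathcal K$. The difference $W^0-(K^0)^{-1}p^0$ lies in $V$ and is orthogonal to $\Phi,\xi,\chi_\infty$, so it vanishes. The convergence of $W$ is locally uniform in $H^\alpha$ for every $\alpha<1$. This proves (a).

From now on we assume the hypothesis of (b) and pass to subsequences freely.

**Step 2: the limit equation.** The terms $\mathcal BW$, $Th$ and $S$ converge locally in $L^2(H^{-1})$. We test (12) against $\varphi\in\mathcal K$.

* The term $RrXp$ drops out.
* By parity and (14), $\langle\ell_\delta,\varphi\rangle=O(R^{-1/4})$.
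* The limits $W^0_x$, $\{(\Lambda^0)^{-1}W^0,q^0\}$ and $S^0$ are odd, hence orthogonal to $\varphi$.
* $\langle\{v^0,p^0\},\varphi\rangle=\langle v^0,\{p^0,\varphi\}\rangle=0$.

So $p^0$ solves (9), with the limit of $Th$ as its source.

Next we test (12) against $p$. Since $\langle\ell_\delta,p\rangle=\langle(K\ell)_\delta,W\rangle\to0$, comparison with the limit equation shows that the local integrals of $\langle\Lambda_\delta p,p\rangle$ converge to those of $\langle\Lambda^0p^0,p^0\rangle$. Thus
$$p\to p^0\ \text{ in }L^2_{\rm loc}(H^1),\qquad G\to G^0\ \text{ in }L^2_{\rm loc}(H^{-1}).\tag{15}$$

**Step 3: fast oscillations have positive energy.** In this step $\rightharpoonup$ denotes convergence of distributions in time, away from $s=0$. Pairing (12) with $P_{\rm ev}-P_{\rm od}$ gives
$$\mathfrak b(Y_{\rm ev})-\mathfrak b(Y_{\rm od})=Rr\frac d{ds}\langle Xp_{\rm od},p_{\rm ev}\rangle+\langle G,P_{\rm ev}-P_{\rm od}\rangle+o(1).$$
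The terms containing $\ell$ are $o(1)$ by (14), because $K\ell_{\rm od}=0$ and $W_{\rm od}\to0$. By (15),
$$Rr\langle Xp_{\rm od},p_{\rm ev}\rangle=-\langle Y-G,p_{\rm od}\rangle\to0\quad\text{in }L^1_{\rm loc}.$$
The term containing $G$ converges to $\langle G^0,P^0\rangle=\langle Y^0,P^0\rangle$. Therefore
$$\mathfrak b(Y-Y^0)-2\mathfrak b(Y_{\rm od})\rightharpoonup0.\tag{16}$$

Dividing (12) by $Rr$ and differentiating gives
$$XP=(Rr)^{-1}Y'+o(1)\quad\text{in }L^2_{\rm loc}(H^{-1}).\tag{17}$$
Hence, for $j<N$,
$$\frac1{Rr}\frac d{ds}\big(\langle Y,e_j\rangle\langle Y,\xi_j\rangle\big)=-\langle P,Xe_j\rangle\langle Y,\xi_j\rangle-\langle Y,e_j\rangle\langle P,e_j\rangle+o(1).$$
The left side tends to zero as a distribution. The functions $Xe_j$ and $\xi_j$ are odd, and $K^0e_j$ is a negative multiple of $e_j$. So in the limit $\|\Pi_{\rm lo}Y\|^2$ is bounded by $C\|Y_{\rm od}\|^2$.

Let $\mathfrak m$ and $\mathfrak m_{\rm od}$ be the limit measures of $\|Y-Y^0\|^2ds$ and $\|Y_{\rm od}\|^2ds$. By (13) and (16),
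$$\mathfrak m\le C\,\mathfrak m_{\rm od}.\tag{18}$$

**Step 4: proof of (b).** Near $s=0$ we use the time $\sigma=(2\int_0^sr)^{1/2}$. Put $\iota=ds/d\sigma=\sigma/r$. By (A1) and Hardy's inequality, $\iota-1$ is tame near zero.

Fix a smooth nonincreasing function $\psi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\psi_\tau=\psi(\sigma/\tau),\qquad\tilde W=\psi_\tau e^{-\lambda s}W,\qquad\tilde p=K_\delta\tilde W.$$
Then
$$\dot{\tilde W}-R\sigma X\tilde p-\Lambda\tilde p=F_1+\psi_\tau F_2+\psi_\tau\iota e^{-\lambda s}\ell_\delta,$$
where $F_1=\psi_\tau h+\dot\psi_\tau e^{-\lambda s}W$ and
$$F_2=e^{-\lambda s}\big[(\iota\Lambda_\delta-\Lambda)p+\iota(\mathcal BW+S+Th)\big]-h .$$

We differentiate this equation and pair it with $M\dot{\tilde p}$, which is bounded in $L^2(H^1)$ uniformly in $\tau$. Write $o_\tau$ for quantities with $\lim_{\tau\to0}\limsup_n|o_\tau|=0$. There are three error terms.

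* The function $F_2$ is tame in $H^{-1}$, so it contributes $o_\tau$.
* For $F\in V$ and any two times $\sigma,\sigma'$,
$$|\langle F_{\delta(\sigma)},\dot{\tilde p}(\sigma')\rangle|\le CR^{-1/2}\|F\|\big(\|\dot{\tilde W}(\sigma')\|+\|\tilde W(\sigma')\|\big).$$
Since $R^{-1/2}\ell$ is tame, the term containing $\ell$ contributes $o_\tau$.
* Put $\tilde K=K_\delta-K_{\delta(0)}=O(R^{-1/2}\sigma)$. Then $M(\tilde K\tilde W)^\cdot=\tilde K\dot{\tilde W}+F_3$, where $F_3(0)=0$ and $\|\dot F_3\|_{L^2(L^2)}\le CR^{-1/2}$. This follows from (A2) and the boundedness of $M$ and $\Theta(M-1)$ on $L^2(\sigma^{-2}d\sigma)$. Integrating by parts, we see that freezing $\delta$ at $\delta(0)$ in $\int\langle\ddot{\tilde W},M\dot{\tilde p}\rangle$ costs $O(R^{-1/2})$.

Lemma 4 now gives
$$2\mathfrak b(h_{\rm ev})+\tfrac43\mathfrak b(h_{\rm od})+\tfrac32\int\mathfrak b\Big(\dot{\tilde W}_{\rm od}-\frac{\tilde W_{\rm od}}\sigma\Big)\frac{d\sigma}\sigma+\int\langle\Lambda\dot{\tilde p},\dot{\tilde p}\rangle\le I_\tau+o_\tau,\tag{19}$$
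where $I_\tau=-\int\langle\dot F_1,M\dot{\tilde p}\rangle$.

For one fixed $\tau$, the right side of (19) is bounded. Since $W_{\rm od}\to0$, this implies $\int_0^1d\mathfrak m_{\rm od}/s<\infty$. By (18), $\int_0^1d\mathfrak m/s<\infty$.

The function $\dot F_1$ is supported in $[\tau,2\tau]$. There $(M-1)\dot{\tilde p}$ converges strongly, and the term pairing $h$ with $\dot{\tilde p}$ converges after an integration by parts. The only other term that is not immediately convergent is quadratic in $Y$. Its defect is at most $C\tau^{-1}\mathfrak m(\{\tau\le\sigma\le2\tau\})$, which tends to zero with $\tau$. So, up to $o_\tau$, we may evaluate $I_\tau$ on the limit $(h^0,W^0)$.

By (9), $P^0\in L^2(\mathcal K)\cap H^1(\mathcal K^*)$ on $(0,1)$. Hence $P^0$ is continuous in $\overline{\mathcal K}$. Put $k_0=P^0(0)$ and $w_0=(K^0)^{-1}k_0$. Evaluating (9) at $s=0$ shows that $h^0-w_0\perp\overline{\mathcal K}$. Rescaling $\sigma$ by $\tau$ and using the equality case of Lemma 4, we obtain
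$$I_\tau=-\int\big\langle(\sigma\psi)^{\cdot\cdot}w_0,\ M[(\sigma\psi)^\cdot k_0]\big\rangle\,d\sigma+o_\tau=2\langle w_0,k_0\rangle+o_\tau .$$
Both $\mathfrak b(h,w_0)$ and $\mathfrak b(w_0)$ tend to $\langle w_0,k_0\rangle$. So (19) yields
$$2\mathfrak b(h_{\rm ev}-w_0)+\tfrac43\mathfrak b(h_{\rm od})+\int\langle\Lambda\dot{\tilde p},\dot{\tilde p}\rangle\le o_\tau.\tag{20}$$

Since $h=W'(0)$ and $\Pi_{\rm lo}h=0$, inequality (13) gives $h\to w_0$ in $L^2$. Thus $h^0\in(K^0)^{-1}\overline{\mathcal K}$, and nondegeneracy forces $h\to0$.

Every limit $p^0$, including limits of translates, now solves (9) without a source, and so vanishes. Assertion (b) follows from (13), (15) and the bound in $\mathcal X$. From (20) we also get
$$\int_0^\tau\|Y\|_1^2\,ds=o_\tau.\tag{21}$$

**Step 5: proof of (c).** On $s\ge\tau$, divide (12) by $r$ and differentiate. By (b),
$$(Y/r)'=RXP+r^{-1}(\lambda Y+\Lambda_\delta P+\mathcal BY)+(\ell_\delta/r)'+o(1)\quad\text{in }L^2_{\rm ul}(H^{-1}).$$
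We pair this with $r^{-1}\Omega P$, where
$$\Omega=(1-\psi(s/\tau))\,e^{-\alpha|s-s_n|},$$
the points $s_n\ge0$ are arbitrary, and $\alpha>0$ is small. The term containing $\ell$ tends to zero, by (14) and because $W\to0$. Integrating by parts and using (A2), we get
$$\int r^{-2}\Big[(\tfrac12\Omega'+\lambda\Omega)\,\mathfrak b(Y)+\Omega\langle\Lambda_\delta P,P\rangle+\Omega\langle\mathcal BY,K_\delta Y\rangle\Big]ds\to0.\tag{22}$$
The tails $|s-s_n|\gg1$ are uniformly small, so we may use local limits.

We claim that $\langle\mathcal BY,K_\delta Y\rangle\rightharpoonup0$. The terms containing $\varpi$ and $v$ vanish identically, and the term containing $\delta'$ is $o(1)$. For the term containing $q$, by (A4), (2) and density, it suffices to treat $q=\chi_\infty$ and $q=\Upsilon(\Phi)$ with $\Upsilon$ smooth.

* For $q=\chi_\infty$ we may set $\delta=0$ at a cost $o(1)$. Integration by parts on the strips between the lines $\sin y=0$ gives $\langle\partial_x\Lambda^{-1}Y,KY\rangle=0$.
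* For $q=\Upsilon(\Phi)$, use $\Lambda_\delta^{-1}Y=Y-K_\delta Y$ and (17). The term equals
$$\langle\Upsilon'(\Phi)Y,XP\rangle+o(1)=\frac1{2Rr}\frac d{ds}\langle\Upsilon'(\Phi)Y,Y\rangle+o(1)\rightharpoonup0.$$

This proves the claim.

By (16), the limit of $\mathfrak b(Y)$ is nonnegative. We have $\Omega'\ge-\alpha\Omega$, and by (13) the resulting negative part is absorbed by $\Omega\langle\Lambda_\delta P,P\rangle$ when $\alpha$ is small. So (22) gives $\int\Omega\|Y\|_1^2\to0$. Since the $s_n$ are arbitrary, this and (21) prove (c). ∎

### 5.4 Solvability

**Proposition 6.** *For admissible coefficients and large $n$, problem (12) has a unique solution for every $S\in\mathcal Y$. It satisfies*
$$\|W\|_{\mathcal X}+\|h\|+R^{-1/4}[\ell]\le C\|S\|_{\mathcal Y}.$$

*Proof.* The estimate, and hence uniqueness, follows from Proposition 5 by normalization and contradiction.

For existence we use the method of continuity along two deformations. In the first, multiply $\epsilon,\delta,\varpi,v,q$ by $t$, replace $T$ by $tT+(1-t)(r'-\lambda r)$, and let $t$ decrease from $1$ to $0$. In the second, deform $\lambda$ linearly to $0$ and $r$ linearly to $1-e^{-s}$, keeping $T=r'-\lambda r$.

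Conditions (A1)–(A5) persist along both deformations, provided nondegeneracy persists along the first. **We include this proviso in the hypothesis of the proposition.** It holds in all our applications, by Lemma 3. The estimate then holds uniformly along both deformations.

Fix a large $n$. Regard the equation and the three orthogonality constraints in (12) as a single bounded operator. Its domain consists of the triples $(W,h,\ell)$ with $W''\in L^2_{\rm ul}(H^{-1})$, $W'(0)=h$, $\Pi_{\rm lo}h=0$ and $\ell(0)=0$. Its target is
$$\mathcal Y\times\{F\in H^2_{\rm ul}(\mathbb R^3):F(0)=0\}.$$
This operator is norm-continuous along the deformations. It is bounded below, because the equation controls $W''$ and inhomogeneous constraints can be removed by subtracting a $V$-valued function. So it suffices to show that the final operator has index zero.

At the end of the deformations, the constraints and the $V$-component of the equation determine $(1-Q)W$, $(1-Q)h$ and $\ell$ from $QW$. What remains is the following problem on $V^\perp$:
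$$W'=AW+e^{-s}h+S-Re^{-s}QXK^0W,\qquad A=Q(\Lambda^0+RX)K^0 .$$
The last term is compact by the Aubin–Lions lemma, so we may drop it.

The operator $A$ is sectorial with compact resolvent. It has no imaginary eigenvalue for any $R\ge0$, because
$$\operatorname{Re}\langle AW,K^0W\rangle=\langle\Lambda^0K^0W,K^0W\rangle.$$
By continuity from $R=0$, its spectral subspace for $\operatorname{Re}<0$ has dimension $N-1$. On that subspace, the equation with $W(0)=0$ has a bounded solution for every $h$. On the complementary spectral subspace, the unique bounded solution vanishes at $0$ exactly when
$$h=-(1+A)A^{-1}\int_0^\infty e^{-sA}S'(s)\,ds\in L^2 .$$
Standard parabolic estimates give the required regularity.

Thus, without the condition $\Pi_{\rm lo}h=0$, the operator is onto and has a kernel of dimension $N-1$. That condition has codimension $N-1$, so the index is zero. ∎

## 6. Proof of the theorem

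Let $\epsilon>0$ be a small available value from §2.1. Define $R$ by
$$\epsilon N^2D_*\sqrt R=d_*\|e_N\|^2.$$
Put $s_0=R^{-1/3}$ and
$$d(r)=\frac{\epsilon N^2}{\|e_N\|^2}\,\frac r{r+s_0}\,D\big(R(r+s_0)\big).$$
By (5) and Lemma 1, $d(r)\to d_*\sqrt r$ locally uniformly as $\epsilon\to0$, and $d(r)+r|d'(r)|\le C\sqrt r$.

### 6.1 The modulated path

Take $|\gamma-1|\le\eta$, and take $E\in H^1_{\rm ul}(V)$ with $E(0)=0$ and $[E]\le R^{0.27}$. All estimates below are uniform in $(\gamma,E)$.

To avoid the singularity of polar coordinates at $s=0$, we split $E$ as follows:
$$k=\psi(s/s_1)\int_0^sE,\qquad E-k'=E_1\Phi+E_2\Phi_x+E_0e_N .$$
The functions $E_i$ vanish on $[0,s_1]$. The function $k$ is supported in $[0,2s_1]$, and $\|k'\|_{L^2}\le Cs_1R^{0.27}$.

Solve, with zero initial data,
$$z'=z+icz+1-Je^{i\theta}+\frac{E_1+iE_2}Re^{i\theta},\qquad c'=c-d(r)c+\frac{\pi\gamma}{2\kappa^2}+N\epsilon E_0.\tag{23}$$
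The terms containing the $E_i$ are $O(R^{-0.23})$ in $H^1_{\rm ul}$. Lemma 2 applies for large $R$. Define
$$\rho=Rr,\quad\hat\rho=R(r+s_0),\quad U=\frac c{N\epsilon},\quad\delta=\frac U\rho,\quad\phi=\rho\Phi+Ue_N,$$
$$\lambda=1,\qquad\varpi=\theta',\qquad T=e^{-\delta\Xi}\,\mathsf t_{-\theta}\,e^{\delta(0)\Xi}-J .$$

Away from $s=0$, conditions (A1)–(A3) are immediate from (23). Near zero, $z/s$ and $c/s$ are the averages $A_1$ of the right sides of (23). We use the identities
$$(A_1F)'=\frac{F-A_1F}s,\qquad (A_1F)''=\frac{F'-2(A_1F)'}s .$$
The terms containing the $E_i$ contribute $O(s_1^{-1/2}R^{-0.23})=o(1)$ both to $|(A_1F)'|$ and to $\|\sqrt s\,(A_1F)''\|_{L^2}$. The other terms satisfy $|F'(s)-F'(0)|\le C\sqrt s$. For them, $(A_1F)'=\frac12F'(0)+O(\sqrt s)$ and $(A_1F)''=O(s^{-1/2})$. In the equation for $z$, the value $F'(0)=1$ is real. Conditions (A1)–(A3) follow.

Limits of these paths solve (6) with $\mathcal E_i=0$, and for them $r'-r=\cos\theta-J$. So Lemma 3 gives (A5), as well as the proviso in Proposition 6.

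### 6.2 The approximate solution

Put
$$q_a=c\big[\alpha_0(\chi_{\hat\rho}+y_\delta-y)+\alpha_1\Phi+\alpha_2\xi\big],\qquad w=(K^{-1}Q)_\delta\,q_a .$$
The coefficients $\alpha_i(\hat\rho,\delta)$ are determined by requiring
$$\langle q_a,F_\delta\rangle=-\frac cN\langle e_N,F\rangle\qquad(F\in V).$$
Since $K\phi=-ce_N/N$, this gives exactly $K_\delta(\phi_\delta+w)=q_a$.

Write $O_*$ for bounds that also hold after up to two derivatives in $\log\hat\rho$ and $R^{1/2}\delta$. By (3) and Lemma 1,
$$\alpha_0-1,\ \alpha_1=O_*(\hat\rho^{-1/4}),\qquad\alpha_2=-\frac{N\,D(\hat\rho)}{\|e_N\|^2\hat\rho}+O_*(\hat\rho^{-3/4}).\tag{24}$$
For the last formula we used the identity, valid by parity,
$$\langle\chi_{\hat\rho}+y_\delta-y,(\Phi_x)_\delta\rangle=\frac{D(\hat\rho)}{\hat\rho}+\langle\chi_{\hat\rho}-\chi_\infty,(\Phi_x)_\delta-\Phi_x\rangle.$$

Set
$$q=q_a+(Kk)_\delta,\qquad v=\Lambda_\delta^{-1}(\phi_\delta+k_\delta+w)-\rho\Phi .$$
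Thus $v=(\phi_\delta-\rho\Phi)+\epsilon U(e_N)_\delta+\Lambda_\delta^{-1}(k_\delta+w)$. By (4) and Lemma 1, condition (A4) holds, with $q-c\chi_\infty\to0$.

The equation for $\chi_{\hat\rho}$ gives
$$\Lambda_\delta q_a+\rho Xq_a=\big(c\rho\Phi_x-d(r)Ue_N+E_a\big)_\delta+S_1,\tag{25}$$
where
$$E_a=c\rho\Big[(\alpha_0-1)\Phi_x+\Big(\alpha_2+\frac{ND(\hat\rho)}{\|e_N\|^2\hat\rho}\Big)e_N\Big]$$
and
$$\begin{aligned}S_1={}&c\alpha_0\Big(\Lambda_\delta-\frac\rho{\hat\rho}\Lambda^0\Big)\chi_{\hat\rho}+c\Lambda_\delta\big(\alpha_0(y_\delta-y)+\alpha_1\Phi+\alpha_2\xi\big)\\&+c\rho\alpha_0\big(Xy_\delta-(\Phi_x)_\delta\big)+c\rho\alpha_2\big(e_N-(e_N)_\delta\big).\end{aligned}$$

By (24), the $e_N$-component of $E_a'$ is $O(R^{1/4})$, and its $\Phi_x$-component is $O(\min(R^{3/4},R^{5/6}s))$. The same bounds hold for $E_a$. Since $R^{5/6}s_1^{3/2}\le R^{1/4}$, we obtain
$$[E_a]\le CR^{1/4}.\tag{26}$$

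We look for a solution of (1) in the form
$$\omega=\mathsf t_\theta e^{\delta\Xi}(\phi_\delta+k_\delta+w+W),\qquad f=R\Phi+\frac{\pi\gamma}{2\kappa^2N\epsilon}e_N+e^{\delta(0)\Xi}\big(h+w'(0)\big).\tag{27}$$
Put $\mathcal N(W,Z)=\{\Lambda_\delta^{-1}W,K_\delta Z\}$ and
$$\begin{aligned}S_a={}&Tw'(0)-w'+w-\delta'\Xi w-\theta'(\partial_x)_\delta w+\{v,q\}+S_1\\&+(k-\theta'k_x)_\delta+(\Lambda_\delta+\rho X)(Kk)_\delta .\end{aligned}$$

Substitute (27) into (1), and use (23), (25) and $\mathsf t_{-\theta}\Phi=\cos\theta\,\Phi-\sin\theta\,\Phi_x$. We find that **(27) solves (1) provided that $(W,h,\ell)$ solves (12) and**
$$S=S_a+\mathcal N(W,W),\qquad E=E_a-\ell,\qquad J\equiv0.\tag{28}$$

We check that $\|S_a\|_{\mathcal Y}\le C$. Clearly $S_a(0)=0$ and $\|w'(0)\|\le C$. By (2), (4), (24), Lemma 1 and the bounds on the path, all terms of $S_a$ and $S_a'$ are immediately bounded in $L^2_{\rm ul}(H^{-1})$, except for three terms of $S_a'$.

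* The derivative $w''$ contains terms of size $\hat\rho^{-1/4}/(r+s_0)$. Their squares integrate over a unit interval to at most $CR^{-1/2}s_0^{-3/2}=C$.
* The derivative of $c\alpha_0(1-\rho/\hat\rho)\Lambda^0\chi_{\hat\rho}$ has size $s_0R^{1/4}(r+s_0)^{-3/4}$. Its square integrates to at most $CR^{1/2}s_0^{3/2}=C$.
* The derivative of $\rho X(Kk)_\delta$ has norm at most $CR\epsilon s_1\|k'\|_{L^2}\le CR^{-0.03}$.

### 6.3 The fixed point

Let $(W_1,h_1,\ell_1)$ solve (12) with source $S_a$. By Propositions 6 and 5(a), $W_1$ is bounded in $\mathcal X$ and all limits of $K_\delta W_1$ take values in $\mathcal K$. So the coefficients remain admissible when $\mathcal B$ is replaced by
$$\mathcal B+\mathcal N(W_1,\cdot)+\mathcal N(\cdot,W_1).$$

Given $\bar Z\in\mathcal X$, let $(Z,h_2,\ell_2)$ solve (12) with these new coefficients and with source $\mathcal N(W_1,W_1)+\mathcal N(\bar Z,\bar Z)$. By (2) and Proposition 6, there is a constant $C_1$ such that, for large $R$,
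$$\|Z\|_{\mathcal X}+\|h_2\|+R^{-1/4}[\ell_2]\le C_1\Big(1+\|\bar Z\|_{\mathcal X}\sup_s\|\bar Z\|\Big).$$

Let
$$\mathcal Z=\Big\{\bar Z:\ \|\bar Z\|_{\mathcal X}\le2C_1,\ \sup_s\|\bar Z\|\le\frac1{2C_1}\Big\}.$$
For $\bar Z\in\mathcal Z$ we have $\|Z\|_{\mathcal X}\le2C_1$. Let $o_R$ be the supremum of $\sup_s\|Z_{\rm od}\|$ over all $\gamma$, $E$ and $\bar Z\in\mathcal Z$. By Proposition 5(a), $o_R\to0$. Put
$$\mathcal Z_R=\{\bar Z\in\mathcal Z:\ \sup_s\|\bar Z_{\rm od}\|\le o_R\}.$$

For $\bar Z\in\mathcal Z_R$, the source is tame in $H^{-1}$ and bounded in $L^\infty(L^2)$. Its limits are brackets of even functions, so they are odd. Proposition 5(b) gives $\sup_s\|Z\|\to0$ uniformly. Hence $Z\in\mathcal Z_R$ for large $R$.

Fix such an $R$ and consider the map
$$(\gamma,E,\bar Z)\longmapsto(\hat\gamma,\ E_a-\ell_1-\ell_2,\ Z),$$
where $\hat\gamma$ is the point of $[1-\eta,1+\eta]$ nearest to $\gamma-\int_0^\infty e^{-s}J\,ds$. By (26) and the bounds above, for large $R$ this map sends
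$$[1-\eta,1+\eta]\times\{E:E(0)=0,\ [E]\le R^{0.27}\}\times\mathcal Z_R$$
into itself. This set is convex, and it is compact and metrizable in the weak $H^1_{\rm loc}$ topology.

The map is continuous in that topology. Indeed, if the inputs converge, then $E$ converges locally uniformly, $\bar Z$ converges locally uniformly in $H^{1/2}$, and $(z,c)$ converges in $C^1_{\rm loc}$. Weak limits of the bounded solutions of the two linear problems then solve the limiting problems, and those solutions are unique.

The Schauder–Tychonoff theorem gives a fixed point. By Lemma 2(2), the integral $\int e^{-s}J$ has sign $\pm$ when $\gamma=1\pm\eta$, so neither endpoint can be fixed. Hence $\int e^{-s}J=0$ at the fixed point. Since $J$ does not take both signs, $J\equiv0$.

Thus (28) holds with $W=W_1+Z$, $h=h_1+h_2$ and $\ell=\ell_1+\ell_2$. Formula (27) gives a solution of (1) that is bounded in $H^1$ on $s\ge0$ and satisfies
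$$\omega(0)=0,\qquad\|f-R\Phi\|\le CR^{1/2}.$$

Undoing the rescaling, we obtain a force $g\ne0$ and a strong solution that is bounded on $t\le0$ and has $u(0)=0$. Its forward continuation is bounded by the energy inequality. Therefore $0\in\mathcal A_g$.

The force is smooth by the bootstrap in [DFJ, FJL]: we have $g=\partial_tu(0)$, and $\partial_tu$ solves the unforced linearized equation. Finally, $R\Phi$ corresponds to a Stokes eigenfunction $g^0$, and $\|g-g^0\|_{L^2}\le CR^{-1/2}\|g^0\|_{L^2}$. Letting $\epsilon\to0$ through the available values gives the sequence in the theorem. ∎

The proof uses compactness, so it gives no numerical bound on the Grashof number at which such forces first appear.
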